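\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\1}{\mathbf{1}}

\begin{document}
\title[Errors-in-variables regression with unknown errors]{Errors-in-variables regression at the minimax rate when the error distribution is unknown}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the model $Y=f(X)+\xi$, $Z=X+\varepsilon$, when the function $f$, the density $g$ of $X$ and the laws of both errors are unknown, and the only data are $n$ copies of $(Y,Z)$. Suppose that $g$ is bounded away from zero on its support, an unknown interval, that $f$ takes different values at the two ends, and that $f$ and $g$ have Sobolev smoothness $s>1$ on this interval. We construct an estimator of $f$ whose squared $\LL_2$-risk is of order $n^{-2s/(2s+2\alpha+1)}$ when $\varepsilon$ is ordinary smooth of order $\alpha$. This is the minimax rate for a known error law, and the estimator uses neither $s$ nor $\alpha$. The smoothness threshold is sharp: if the smoothness of $g$ is less than $1$, no estimator converges faster than a power of $\ln n$. The same happens if $g$ decreases smoothly to zero. A variant of the upper bound covers binary responses.
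\end{abstract}
\maketitle

\noindent Blind deconvolution. Errors-in-variables. Minimax estimation. Nonparametric regression. Unknown error distribution.

\section{Introduction}

Let $(Y_k,Z_k)$, $k=1,\dots,n$, be independent copies of a pair $(Y,Z)$ such that
\begin{equation}\label{model}
Y=f(X)+\xi,\qquad Z=X+\varepsilon,
\end{equation}
where $X,\xi,\varepsilon$ are independent and unobserved, and $\xi,\varepsilon$ are centered. We want to estimate $f$. The density $g$ of $X$, the law of $\xi$ and the law of $\varepsilon$ are all unknown. There are no repeated measurements, instruments or validation data.

The theory of this model has mostly been built for a known law of $\varepsilon$. Fan and Truong (1993) found the minimax rates. If $f$ and $g$ have smoothness $s$ and the characteristic function of $\varepsilon$ decays like $|t|^{-\alpha}$, the squared risk has order $n^{-2s/(2s+2\alpha+1)}$. Comte and Taupin (2005), whose paper is our starting point, reach this rate without knowing $s$, by a ratio of two penalized projection estimators. See also Delaigle, Fan and Carroll (2009) and Chichignoud \emph{et al.} (2017). All these methods divide by the characteristic function of $\varepsilon$, which is seldom available. It can be estimated from extra data (Delaigle, Hall and Meister (2008), Johannes (2009)). In density deconvolution it can also be recovered under a parametric or a symmetry assumption (Butucea and Matias (2005), Delaigle and Hall (2016)).

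Whether the pairs $(Y_k,Z_k)$ alone are enough is an old question, settled for linear $f$ by Reiers{\o}l (1950). Schennach and Hu (2013) proved that, under regularity conditions, the nonparametric model is identified outside a small parametric family. Their estimation method is for a parametric $f$. Gassiat, Le Corff and Leh\'ericy (2022) proved identification for light-tailed vectors observed with an unknown noise having two independent blocks, a framework that includes \eqref{model}. In that framework Capitao-Miniconi, Gassiat and Leh\'ericy (2023) estimate the support of the signal, here the graph of $f$, at a logarithmic rate. We know of no polynomial rate for a nonparametric $f$ in this problem.

We show that the rate for a known error law is attainable, under the most common assumption of random design regression: $g$ is bounded away from zero on an interval and vanishes elsewhere. We also need $s>1$, and different values of $f$ at the two ends of the interval. The estimator adapts to $s$ and to the error law. This law may be asymmetric or discrete, and its characteristic function may have zeros. We then show that none of the three conditions can be dropped. In particular, for ordinary smooth errors the minimax rate passes from polynomial to at best logarithmic when the smoothness of $g$ falls below $1$.

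The method regards \eqref{model} as a multichannel blind deconvolution problem: several functions of the form $g\,\chi(f)$ are observed through the same unknown filter. The elimination of the filter by cross products, and the role of common zeros, are classical for finite sequences (Xu, Liu, Tong and Kailath (1995)). The contrast of Gassiat \emph{et al.} (2022) rests on a related elimination. The idea that a sharp edge carries information on the blur appears in Hall and Qiu (2007) and in Kneip, Simar and Van Keilegom (2015). Our main new tool is a stability inequality, Proposition \ref{stab}, which shows that eliminating the filter costs only a constant factor.

Section 2 defines the estimators. Section 3 contains the upper and lower bounds, and Section 4 their proofs.

\section{Description of the estimators}

We write $h^*(z)=\int e^{izx}h(x)dx$, and $\phi_\xi,\phi_\varepsilon$ for the characteristic functions of the errors. The norm of $\LL_2(B)$ is $\|\cdot\|_{2,B}$, and $B$ is omitted when it is the whole space. We set $\|h\|^2_{H^s(\R)}=(2\pi)^{-1}\int(1+t^2)^s|h^*(t)|^2dt$. For an interval $I$, $\|h\|_{H^s(I)}$ is the least norm of an extension of $h|_I$ to $\R$. It increases with $s$, and it dominates $\sup_I|h|$ when $s\ge1$. For complex vectors, $|x|$ is the Euclidean norm and $x\wedge y=(x_jy_k-x_ky_j)_{j<k}$. By Lagrange's identity,
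\begin{equation}\label{lagrange}
|x\wedge y|=|x|\,\min_{\lambda\in\C}|y-\lambda x|.
\end{equation}
The only input of the procedure is an a priori bound $M\ge1$. We put $v=1/(2M)$.

\subsection{Parameter sets}
For $s\ge1$, let $\Theta_s$ be the set of $\theta=(b,F,G,\mu)$ such that $1/M\le b\le M$, $F$ is a real function and $G$ a probability density on $[0,b]$,
\[
\|F\|_{H^s([0,b])}\le M,\quad \|G\|_{H^s([0,b])}\le M,\quad G\ge 1/M,\quad |F(b)-F(0)|\ge1/M,
\]
and $\mu=(\mu_j)_{|j|\le2}\in\C^5$ satisfies $\mu_0=1$ and $|\mu_j-1|\le1/2$. These sets decrease with $s$. To $\theta$ we attach the $\C^5$-valued function
\[
u_\theta=\big(\mu_j\,G\,e^{ijvF}\,\1_{[0,b]}\big)_{|j|\le2}.
\]

\subsection{Construction of the contrast}
Let
\[
\hat m(t)=\Big(\frac1n\sum_{k=1}^ne^{ijvY_k+itZ_k}\Big)_{|j|\le2},\qquad m(t)=\E\,\hat m(t).
\]
If $g$ has support $[a,a+b]$, set $\theta_0=(b,f(a+\cdot),g(a+\cdot),(\phi_\xi(jv))_j)$. By independence,
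\begin{equation}\label{mean}
m(t)=e^{ita}\phi_\varepsilon(t)\,u_{\theta_0}^*(t).
\end{equation}
The error law thus multiplies the five coordinates by the same number. We remove this number by least squares, at each frequency:
\[
\gamma_{n,T}(\theta)=\int_{-T}^T\min_{\lambda\in\C}|\hat m(t)-\lambda u_\theta^*(t)|^2dt.
\]

\subsection{Construction of the adaptive estimators}
Call $\theta$ \emph{admissible} if
\[
\gamma_{n,T}(\theta)\le 50\,T/n\quad\text{for all integers }T\in[\ln^2n,\,n].
\]
Let $\hat s$ be the largest $s$ in $\{1+k/n:0\le k\le n^2\}$ for which $\Theta_s$ has an admissible element, and let $\hat\theta=(\hat b,\hat F,\hat G,\hat\mu)$ be such an element. If there is none, $\hat\theta$ is a fixed point of $\Theta_1$. Extend $\hat F$ and $\hat G$ continuously to $\R$ by constants on both sides, and define
\[
\hat a=\bar Z-\int_0^{\hat b}x\hat G(x)dx,\qquad \hat g=\hat G(\cdot-\hat a),\qquad
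\hat f=\hat F(\cdot-\hat a)+\bar Y-\int_0^{\hat b}\hat F\hat G,
\]
where $\bar Y,\bar Z$ are the sample means.

\begin{rem}{\rm
Each $\Theta_s$ is compact for the convergence of $b$ and $\mu$ together with the uniform convergence of $F(b\,\cdot)$ and $G(b\,\cdot)$ on $[0,1]$. The contrast is continuous in $\theta$ and in the data, by dominated convergence, because $u_\theta^*$ has isolated zeros. Hence $\hat\theta$ can be chosen measurably.}
\end{rem}

\section{Rates of convergence and adaptivity}

\subsection{Assumptions}
Let $s>1$ and $r>0$. We denote by $\mathcal P_{s,r}$ the set of models \eqref{model} with the following properties.
\begin{itemize}
\item[$(\mathbf A_1)$] $\E\xi=\E\varepsilon=0$, $\E\xi^2\le M$ and $\E\varepsilon^2\le M$.
\item[$(\mathbf A_2)$] $g$ vanishes outside an interval $I=[a,a+b]$ with $1/M\le b\le M$. Moreover $\|f\|_{H^s(I)}\le M$ and $\|g\|_{H^r(I)}\le M$.
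\item[$(\mathbf A_3)$] $g\ge1/M$ on $I$.
\item[$(\mathbf A_4)$] $|f(a+b)-f(a)|\ge1/M$.
\end{itemize}
Both $a$ and $b$ are unknown. The function $f$ may be linear, have flat parts, or oscillate infinitely often. Since $|\phi_\xi(jv)-1|\le 2Mv^2\le1/2$, we have $\theta_0\in\Theta_s$ on $\mathcal P_{s,s}$.

For $\alpha\ge0$ and a fixed $\kappa\in(0,1/2]$, the class $\mathcal P_{s,r}(\alpha)$ is defined by one more condition.
\begin{itemize}
\item[$(\mathbf A_5)$] The set $\{t:|\phi_\varepsilon(t)|\ge\kappa(1+|t|)^{-\alpha}\}$ meets every interval of length $1/\kappa$ in a set of measure at least $\kappa$.
\end{itemize}
This is weaker than the usual lower bound for ordinary smooth errors. It covers Laplace and gamma errors, and also uniform errors, with $\alpha=1$.

\subsection{A stability inequality}
For two parameters $\theta,\tilde\theta$ and $T\ge1$, let
\begin{align*}
d(\theta,\tilde\theta)&=|b-\tilde b|+\|u_\theta-u_{\tilde\theta}\|_{2,[0,\min(b,\tilde b)]},\\
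D_T^2(\theta,\tilde\theta)&=\int_{-T}^T(1+t^2)\,|u_{\tilde\theta}^*(t)\wedge u_\theta^*(t)|^2dt.
\end{align*}

\begin{prop}\label{stab}
Let $1<s_0\le s_1$. There is a constant $C=C(M,s_0,s_1)$ such that, for all $s\in[s_0,s_1]$, $\theta,\tilde\theta\in\Theta_s$ and $T\ge1$,
\[
d(\theta,\tilde\theta)\le C\big(D_T(\theta,\tilde\theta)+T^{-s}\big).
\]
\end{prop}

The direction of the vector $u_\theta^*(t)$ on $[-T,T]$ therefore determines $u_\theta$ up to the usual bias $T^{-s}$.

\subsection{Risk bounds: adaptation to the smoothness and to the errors}
Consider the loss
\[
\mathcal L_n=\|\hat f-f\|_{2,I}^2+\|\hat g-g\|_{2,I}^2+|\hat a-a|^2+|\hat b-b|^2.
\]

\begin{thm}\label{upper}
For every $s>1$ and $n\ge3$, the estimators of Section 2 satisfy the following bounds.

\noindent{\bf 1) Ordinary smooth errors.} On $\mathcal P_{s,s}(\alpha)$,
\[
\E\mathcal L_n\le C(M,s,\alpha,\kappa)\,n^{-2s/(2s+2\alpha+1)}.
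\]
{\bf 2) Super smooth errors.} On $\mathcal P_{s,s}$, if $|\phi_\varepsilon(t)|\ge\kappa e^{-\beta|t|^\rho}$ for all $t$, with $\beta,\rho>0$,
\[
\E\mathcal L_n\le C(M,s,\beta,\rho,\kappa)\,(\ln n)^{-2s/\rho}.
\]
{\bf 3) Arbitrary errors.} On $\mathcal P_{s,s}$, $\E\mathcal L_n\le C(M,s)\,(\ln\ln n/\ln n)^{2s}$.
\end{thm}

For $r>1$ the theorem applies to $\mathcal P_{s,r}$ with $\min(s,r)$ in place of $s$. Parts 1 and 2 then give the same exponents as those of Comte and Taupin (2005) for a known error density. Part 3 improves on part 2 when $\rho>1$. The gain comes from the compact support, through the extrapolation argument of Meister (2007).

\subsection{Lower bounds}
Let $A=[1/4,3/4]$. For a class $\mathcal P$, put
\[
\mathcal R_n(\mathcal P)=\inf_{\tilde f}\ \sup\ \E\|\tilde f-f\|_{2,A}^2,
\]
where the infimum is over all estimators and the supremum is over the models of $\mathcal P$ with $I=[0,1]$. In the next two theorems $s>1$, $r>0$, $\alpha>0$, $M$ exceeds a constant $M_0(s,r,\alpha)$, and $n$ is large enough.

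\begin{thm}\label{lower}
There is $c>0$ such that $\mathcal R_n(\mathcal P_{s,r}(\alpha))\ge c\,n^{-2s/(2s+2\alpha+1)}$. This holds already on a subclass in which $g$ and the laws of $\xi$ and $\varepsilon$ are fixed, and hence known.
\end{thm}

For $1<s\le r$, the minimax risk on $\mathcal P_{s,r}(\alpha)$ thus has exact order $n^{-2s/(2s+2\alpha+1)}$, whether the error law is known or not. The next result examines the assumptions one by one.

\begin{thm}\label{sharp}
{\bf 1) Rough design.} If $r<1$, then $\mathcal R_n(\mathcal P_{s,r}(\alpha))\ge(\ln n)^{-K}$ for some finite $K$.

\noindent{\bf 2) Design without edges.} Let $\mathcal P'$ be defined as $\mathcal P_{s,r}(\alpha)$, with $(\mathbf A_3)$ required only on $A$. Then $\mathcal R_n(\mathcal P')\ge(\ln n)^{-K}$ for some finite $K$, and for every $K>2s$ if $\alpha>1$. This holds with a fixed density $g\in C^\infty(\R)$.

\noindent{\bf 3) Equal end values.} Let $\mathcal P''$ be defined as $\mathcal P_{s,r}(\alpha)$, with $(\mathbf A_4)$ replaced by $\max_If-\min_If\ge1/M$. If $\alpha\ge1$, then $\mathcal R_n(\mathcal P'')\ge n^{-1/2-\delta}$ for every fixed $\delta>0$.
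\end{thm}

\noindent{\bf Comments on the lower bounds.}
Parts 1 and 2 compare two models with the same $g$, standard normal $\xi$ and strictly increasing regression functions. The two error laws have the same variance and the same modulus $|\phi_\varepsilon|$, of exact order $|t|^{-\alpha}$. Only the phases differ, so these bounds say nothing about errors that are known to be symmetric.

In part 2, $g$ and $fg$ are smooth on the whole line, which is the setting of Comte and Taupin (2005). In that setting, not knowing the error law turns a polynomial rate into at best a logarithmic one. Part 3 excludes the rate of Theorem \ref{upper} as soon as $s>\alpha+1/2$.

\subsection{Binary and heteroscedastic responses}
Assume now only that $|Y|\le1$, that $f(X)=\E(Y|X)$, and that $\varepsilon$ is centered, has variance at most $M$ and is independent of $(X,Y)$. Modify Section 2 as follows. Drop $\mu$, and take
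\[
u_\theta=(G,FG)\1_{[0,b]},\qquad \hat m(t)=\frac1n\sum_{k=1}^n(1,Y_k)e^{itZ_k},\qquad\hat f=\hat F(\cdot-\hat a).
\]

\begin{thm}\label{binary}
Let $s>1$, and let $\mathcal K$ be a compact subset of $\Theta_s$ such that, for each $\theta\in\mathcal K$, the two coordinates of $u_\theta^*$ have no common zero in $\C$. Under the respective conditions on $\phi_\varepsilon$, the three bounds of Theorem \ref{upper} hold uniformly for $\theta_0\in\mathcal K$, with constants that also depend on $\mathcal K$.
\end{thm}

\begin{rem}{\rm
Common zeros are exceptional. Let $y$ differ from the imaginary parts of the countably many zeros of $g^*$. The transform of $e^{yx}\1_I(x)$ vanishes at none of these zeros. Hence the condition holds for $f+\eta e^{yx}/g$ for all but countably many $\eta$.}
\end{rem}

\section*{Concluding remarks}
If the design has two sharp edges, at which $f$ takes different values, and is smooth enough between them, one sample of $(Y,Z)$ gives the rate of the known error model. If the edges are absent, or if the design is rough enough to hide them, no polynomial rate is possible.

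Some questions remain. We do not treat $r=1$, and for $1<r<s$ our upper and lower bounds are both polynomial but do not match. The constant in Proposition \ref{stab} comes from compactness and is not explicit. The estimator requires the bound $M$, and we give no efficient algorithm to compute it.

\section{Proofs}

The letters $c,C$ denote positive constants that may change from line to line. For $h\in H^1([0,b])$, let $\dot h$ be the derivative on $(0,b)$, and extend $h$ and $\dot h$ by zero. Integration by parts gives
\begin{equation}\label{parts}
-izh^*(z)=h(0)-e^{izb}h(b)+\dot h^*(z).
\end{equation}
Let $\ell=u_\theta$ with $\theta\in\Theta_1$. Then $|vF|\le1/2$ and $1/(2M)\le|\ell_j|\le 3M/2$ on $[0,b]$. The $(0,1)$ entry of $\ell(0)\wedge\ell(b)$ is $\mu_1G(0)G(b)(e^{ivF(b)}-e^{ivF(0)})$, which is bounded away from zero. So $\ell(0)$ and $\ell(b)$ are linearly independent, uniformly in $\theta$. With constants depending only on $M$, we obtain
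\begin{equation}\label{basic}
|\ell^*(t)|\le \frac C{1+|t|}\quad(t\in\R),\qquad |x\wedge\ell(0)|+|x\wedge\ell(b)|\ge c|x|\quad(x\in\C^5).
\end{equation}

\subsection{Two uniqueness lemmas}
In this subsection $\ell=u_\theta$ with $\theta\in\Theta_1$, and $k*\ell(x)=\int_0^xk(x-y)\ell(y)dy$.

\begin{lem}\label{kernel}
Let $w\in\LL_2([0,b];\C^5)$, with $w_0$ real, satisfy $w^*\wedge\ell^*=0$ on $\R$. Then
\[
w=\lambda_0\ell+k*\ell\quad\text{a.e. on }[0,b],
\]
where $\lambda_0\in\R$ and $k$ is a real exponential polynomial. If the vector $\ell^*$ has no zero in $\C$, then $k=0$.
\end{lem}

\begin{proof}
By analytic continuation, $w^*=\lambda\ell^*$ on $\C$, where $\lambda=w_0^*/\ell_0^*$. The function $\lambda$ is meromorphic, and its poles are zeros of the vector $\ell^*$.

Put $E(z)=\max(1,|e^{izb}|)$. For $h\in\LL_1([0,b])$ we have $h^*(z)=o(E(z))$ as $|z|\to\infty$ in $\C$. Indeed, this follows from \eqref{parts} for smooth $h$, and then by density, since $|h^*(z)|\le E(z)\int|h|$. Linear independence gives $|\ell(0)-e^{izb}\ell(b)|\ge cE(z)$. Hence, by \eqref{parts}, $|\ell^*(z)|\ge cE(z)/|z|$ for large $|z|$.

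It follows that $\lambda$ has finitely many poles and that $\lambda(z)=o(|z|)$. So $\lambda$ is a rational function with a finite limit $\lambda_0$ at infinity, and it is constant if it has no pole. By partial fractions, for $\mathrm{Im}\,z$ large, $\lambda(z)-\lambda_0=\int_0^\infty e^{izx}k(x)dx$ with $k$ an exponential polynomial. Since $\lambda$ is real on the imaginary axis, $\lambda_0$ and $k$ are real. Uniqueness for the Laplace transform ends the proof.
\end{proof}

For $x\in\C^5$, let $\nabla^2x=(x_{j+1}-2x_j+x_{j-1})_{|j|\le1}$. Quotients of vectors are taken coordinatewise. Part (i) of the next lemma is identification, and part (ii) is its linearized form.

\begin{lem}\label{ident}
{\rm(i)} If $\tilde\theta\in\Theta_1$ and $u_{\tilde\theta}^*\wedge\ell^*=0$ on $\R$, then $\tilde b=b$ and $u_{\tilde\theta}=\ell$.

{\rm(ii)} Let $w$ be as in Lemma \ref{kernel}. If $\int w_0=0$ and $\nabla^2(w/\ell)$ is a.e. constant on $[0,b]$, then $w=0$.
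\end{lem}

\begin{proof}
For real $\eta$, define a nonnegative trigonometric polynomial and a linear form on $\C^5$ by
\begin{gather*}
P_\eta(y)=\big(1-\cos(y-\eta)\big)\big(1-\cos(y-vF(0))\big)=\sum_{|j|\le2}p_j(\eta)e^{ijy},\\
L_\eta(x)=\sum_{|j|\le2}p_j(\eta)\,x_j/\mu_j.
\end{gather*}
Let $k\ne0$ be a real exponential polynomial. We claim that there is $x_1\in(0,b)$ such that
\begin{equation}\label{sign}
\mathcal I(\eta):=L_\eta\big(k*\ell(x_1)\big)=\int_0^{x_1}k(x_1-y)\,G(y)\,P_\eta(vF(y))\,dy
\end{equation}
is either positive for all $\eta$ or negative for all $\eta$. Being analytic, $k$ has a strict constant sign on some interval $(0,\epsilon)$. Let $x_0<b$ be the largest $x$ such that $F=F(0)$ on $[0,x]$, and take $x_0<x_1<\min(b,x_0+\epsilon)$. The integrand vanishes on $[0,x_0]$ and does not change sign on $(x_0,x_1)$. It is continuous, and it is not identically zero, because $F([x_0,x_1])$ is a nondegenerate interval while $P_\eta$ has isolated zeros. This proves the claim.

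(i) Write $u=u_{\tilde\theta}$. By \eqref{parts} and the Riemann--Lebesgue lemma,
\[
\big(u(0)-e^{it\tilde b}u(\tilde b)\big)\wedge\big(\ell(0)-e^{itb}\ell(b)\big)\to0\quad\text{as }t\to\infty.
\]
If $\tilde b\neq b$, the frequencies $0,b,\tilde b,b+\tilde b$ are distinct, so their four coefficients vanish. Then $u(0)\wedge\ell(0)=u(0)\wedge\ell(b)=0$, which contradicts \eqref{basic}. Thus $\tilde b=b$, and Lemma \ref{kernel} gives $u=\lambda_0\ell+k*\ell$, everywhere on $[0,b]$ by continuity.

At $x=0$ we find $\lambda_0=\tilde G(0)/G(0)>0$ and $\tilde\mu_je^{ijv\tilde F(0)}=\mu_je^{ijvF(0)}$. Hence $u_j=\mu_j\tilde Ge^{ij\vartheta}$, with $\vartheta=v(\tilde F-\tilde F(0)+F(0))$. Suppose that $k\ne0$. Applying $L_\eta$ at $x_1$ gives
\[
\mathcal I(\eta)=\tilde G(x_1)P_\eta(\vartheta(x_1))-\lambda_0G(x_1)P_\eta(vF(x_1)).
\]
This is nonnegative for $\eta=vF(x_1)$ and nonpositive for $\eta=\vartheta(x_1)$, which contradicts the claim. So $k=0$, and $\lambda_0=1$ because $G$ and $\tilde G$ are densities.

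(ii) Use the continuous version $w=\lambda_0\ell+k*\ell$. Since $w(0)=\lambda_0\ell(0)$, the constant $\nabla^2(w/\ell)$ is zero. So $w_j(x)/\ell_j(x)$ is an affine function of $j$ for every $x$. Suppose that $k\ne0$. Then $k*\ell_j(x_1)=(p+jq)\ell_j(x_1)$ for some $p,q\in\C$, and
\[
\mathcal I(\eta)=G(x_1)\big[pP_\eta(vF(x_1))-iqP_\eta'(vF(x_1))\big].
\]
This vanishes for $\eta=vF(x_1)$, which again contradicts the claim. Hence $w=\lambda_0\ell$, and $\lambda_0=\int w_0=0$.
\end{proof}

\subsection{Proof of Proposition \ref{stab}}
Suppose that the inequality fails. Then there is a sequence of quadruples $(s,\theta,\tilde\theta,T)$ along which
\begin{equation}\label{contra}
D_T+T^{-s}=o(d).
\end{equation}
We omit the index of the sequence, pass to subsequences freely, and mark limits by the subscript $\infty$. By symmetry we may assume that $\tau=\tilde b-b\ge0$. Write
\[
\ell=u_\theta,\quad u=u_{\tilde\theta},\quad w=(u-\ell)\1_{[0,b]},\quad\sigma=u\1_{(b,\tilde b]},\quad H(t)=-it\ell^*(t).
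\]
Then $u=\ell+w+\sigma$ and $d=\tau+\|w\|_2$. By \eqref{basic}, $H$ is uniformly bounded.

\smallskip\noindent\emph{Step 1: the two sequences have the same limit.}
Since $d$ is bounded, $T\to\infty$ and $D_T\to0$. Extend $F,G,\tilde F,\tilde G$ to $\R$ with $H^s$ norms at most $M$. As $s\ge s_0>1$, Rellich's theorem lets us assume that these extensions converge in $H^1([0,M])$. We also assume that $b,\tilde b,\mu,\tilde\mu$ converge. The limit parameters lie in $\Theta_1$, and $u_\infty^*\wedge\ell_\infty^*=0$ by Fatou's lemma. Lemma \ref{ident}(i) shows that $u_\infty=\ell_\infty$. Therefore
\begin{equation}\label{conv}
\tau\to0,\quad\|w\|_\infty\to0,\quad\sup_{[b,\tilde b]}|u-\ell(b)|\to0,\quad\dot\ell\to\dot\ell_\infty\ \text{in }\LL_1\text{ and }\LL_2.
\end{equation}

\smallskip\noindent\emph{Step 2: the high frequencies of $w$ are negligible.}
Put $S=\min(T,1/\tau)$, which tends to infinity, and $\delta=\|w\|_2+\tau\sqrt S\ge d$. Then $S^{-s}=o(\delta)$. If $S=T$, this follows from \eqref{contra}. If $S=1/\tau$, it follows from $\delta\ge\sqrt\tau$.

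Since $H^s$ is an algebra, $\|w\|_{H^s([0,b])}\le C$. The interpolation inequalities on $[0,b]$ give
\begin{gather*}
\|w\|_{H^1([0,b])}\le C\delta^{1-1/s}=C\delta S\,(S^{-s}/\delta)^{1/s}=o(\delta S),\\
\|w\|^2_\infty\le C\|w\|_2\|w\|_{H^1([0,b])}=o(\delta^2S).
\end{gather*}
The constants are uniform for $s\in[s_0,s_1]$ and $b\in[1/M,M]$. By \eqref{parts} and Plancherel's formula,
\begin{equation}\label{tail}
\|w^*\|_{2,\{|t|\ge S/2\}}\le C\big(S^{-1/2}\|w\|_\infty+S^{-1}\|\dot w\|_2\big)=o(\delta).
\end{equation}

\smallskip\noindent\emph{Step 3: the difference of the lengths is negligible.}
As $\ell^*\wedge H=0$, we have
\begin{equation}\label{band}
\|(w^*+\sigma^*)\wedge H\|_{2,[-S,S]}\le D_T=o(\delta).
\end{equation}
By \eqref{parts}, \eqref{conv} and the Riemann--Lebesgue lemma, uniformly for $t\in[S/2,S]$,
\[
\sigma^*(t)=\ell(b)\int_b^{\tilde b}e^{itx}dx+o(\tau),\qquad\ell(b)\wedge H(t)=\ell(b)\wedge\ell(0)+o(1).
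\]
The integral has modulus at least $\tau/2$, because $t\tau\le1$. So $|\sigma^*\wedge H|\ge c\tau$ on $[S/2,S]$, and \eqref{tail} and \eqref{band} yield $\tau\sqrt S=o(\delta)$. In particular $\|w\|_2\sim\delta$. Let $W=w/\|w\|_2$. Using $|\sigma^*|\le C\tau$ with \eqref{tail} and \eqref{band} once more, we get
\begin{equation}\label{null}
\|W^*\wedge H\|_2\to0.
\end{equation}

\smallskip\noindent\emph{Step 4: $W$ tends weakly to zero.}
We may assume that $W$ converges weakly in $\LL_2$ to some $W_\infty$, supported in $[0,b_\infty]$. Then $W^*\to W_\infty^*$ pointwise, and $|W^*|\le\sqrt M$. By \eqref{null} and Fatou's lemma, $W_\infty^*\wedge\ell_\infty^*=0$. The coordinate $w_0$ is real, and $\int w_0=-\int\sigma_0=O(\tau)=o(\delta)$. So the coordinate of index $0$ of $W_\infty$ is real and has integral zero.

On $[0,b]$ and for $|j|\le1$, a Taylor expansion gives
\[
\frac{u_{j+1}u_{j-1}\ell_j^2}{\ell_{j+1}\ell_{j-1}u_j^2}-1=\big(\nabla^2(w/\ell)\big)_j+O(|w|^2).
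\]
The left side depends only on $\mu$ and $\tilde\mu$. Since $\|w\|_\infty\to0$, the function $\nabla^2(W/\ell)$ is within $o(1)$ of a constant in $\LL_2([0,b])$. Integrate it against a smooth function with integral zero and compact support in $(0,b_\infty)$, and pass to the limit. We find that $\nabla^2(W_\infty/\ell_\infty)$ is constant. By Lemma \ref{ident}(ii), $W_\infty=0$.

\smallskip\noindent\emph{Step 5: contradiction.}
By \eqref{conv} and dominated convergence,
\[
\|W^*\wedge\dot\ell^*\|_2\le\big\|\,|W^*|\,|\dot\ell_\infty^*|\,\big\|_2+C\|\dot\ell-\dot\ell_\infty\|_2\to0.
\]
With \eqref{parts}, \eqref{null} and Plancherel's formula, this gives
\[
\|W\wedge\ell(0)-W(\cdot-b)\wedge\ell(b)\|_2\to0.
\]
The two terms are supported in $[0,b]$ and $[b,2b]$, so each tends to zero. By \eqref{basic}, $\|W\|_2\to0$, whereas $\|W\|_2=1$.\hfill$\Box$

\subsection{Proof of Theorem \ref{upper}}
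Write $\theta_0=(b,F,G,\mu)$, $\ell=u_{\theta_0}$, $\hat u=u_{\hat\theta}$ and $d=d(\hat\theta,\theta_0)$.

\smallskip\noindent\emph{Reduction to $d$.}
For every $\theta$, the coordinate of index $1$ of $u_\theta$ has modulus at least $1/(2M)$ on its support. Its argument $vF+\arg\mu_1$ is at most $1/2+\pi/6<\pi/2$ in absolute value. So there is a bounded number $e_0$ such that $\hat F-F-e_0$ and $\hat G-G$ have norms at most $Cd$ in $\LL_2([0,\min(b,\hat b)])$.

Extend $F$ and $G$ by constants, as we did for $\hat F$ and $\hat G$. Each of these four functions $h$ satisfies
\begin{equation}\label{shift}
\|h(\cdot+y)-h\|_2\le M|y|.
\end{equation}
If $0<b-\hat b\le1/M$, the translation by $\hat b-b$ maps $[\hat b,b]$ into $[0,\hat b]$, and \eqref{shift} extends the bound $Cd$ to $\LL_2([0,b])$. If $b-\hat b>1/M$, this extension follows from boundedness.

Next, $\E Z=a+\int_0^bxG(x)dx$ and $\E Y=\int_0^bFG$. Hence $\hat a-a=\bar Z-\E Z+O(d)$ and $\int_0^{\hat b}\hat F\hat G=\E Y+e_0+O(d)$. Using \eqref{shift} with $y=a-\hat a$, we conclude that
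\begin{equation}\label{reduce}
\E\mathcal L_n\le C\,\E\big[d^2+(\bar Y-\E Y)^2+(\bar Z-\E Z)^2\big]\le C\,\E d^2+C/n.
\end{equation}
Since $d\le C$, it is enough to consider large $n$.

\smallskip\noindent\emph{The stochastic term.}
Let $\Xi_T=\|\hat m-m\|_{2,[-T,T]}$, so that $\E\Xi_T^2\le10T/n$. This variable is the supremum of the centered empirical means of the functions
\[
\psi_h(Y,Z)=\mathrm{Re}\sum_{|j|\le2}e^{ijvY}h_j^*(Z),
\]
where $h$ runs over a countable dense subset of the unit ball of $\LL_2([-T,T];\C^5)$. They are bounded by $B=\sqrt{10T}$. Since $Z$ has a density bounded by $M$, Plancherel's formula gives $\E\psi_h^2\le V=10\pi M$. Talagrand's inequality, in the form of Bousquet (2002), implies that
\[
\mathbb P\big(\Xi_T>2\E\Xi_T+\sqrt{2Vx/n}+C_0Bx/n\big)\le e^{-x},
\]
with $C_0$ universal. Take $x=2\ln n$, and note that $2\sqrt{10}<\sqrt{50}$. For large $n$, the event
\[
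\Omega=\{\Xi_T^2\le50T/n\text{ for all integers }T\in[\ln^2n,n]\}
\]
has probability at least $1-1/n$. Its complement contributes at most $C/n$ to $\E d^2$. From now on we work on $\Omega$.

By \eqref{mean}, $\gamma_{n,T}(\theta_0)\le\Xi_T^2$, so $\theta_0$ is admissible. Hence $\hat\theta$ is admissible, and both parameters lie in $\Theta_{s-1/n}$. Let
\[
R(z)=(1-iz)\,\hat u^*(z)\wedge\ell^*(z).
\]
As $T^{1/n}\le2$ for $T\le n$, Proposition \ref{stab} gives
\begin{equation}\label{dR}
d\le C\big(\|R\|_{2,[-T,T]}+T^{-s}\big),\qquad1\le T\le n.
\end{equation}
By \eqref{lagrange}, \eqref{mean} and \eqref{basic}, on the real line,
\[
|\phi_\varepsilon R|\le C\min_\lambda|m-\lambda\hat u^*|\le C\big(\min_\lambda|\hat m-\lambda\hat u^*|+|\hat m-m|\big).
\]
Consequently
\begin{equation}\label{phiR}
\int_{-T}^T|\phi_\varepsilon R|^2\le C\,(T+\ln^2n)/n,\qquad0<T\le n.
\end{equation}

\smallskip\noindent{\bf 1)} We use the Logvinenko--Sereda theorem (see Kovrijkine (2001)). It states that if a set $\mathcal E$ meets every interval of length $1/\kappa$ in measure at least $\kappa$, then $\|h\|_2\le C(\kappa,\tau)\|h\|_{2,\mathcal E}$ for all entire $h\in\LL_2(\R)$ of exponential type at most $\tau$.

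Take $T=n^{1/(2s+2\alpha+1)}$ and $\chi(t)=(\sin t/t)^q$, with an integer $q\ge\alpha+1$. The entries of $R\,\chi(\cdot/T)$ have type at most $2M+q$, and $|R(t)|\le C/(1+|t|)$. Apply the theorem with the set in $(\mathbf A_5)$, and then \eqref{phiR} on dyadic shells:
\begin{align*}
\int_{-T}^T|R|^2&\le C\int_{|t|\le n}(1+|t|)^{2\alpha}\chi^2(t/T)\,|\phi_\varepsilon R|^2dt+C\int_{|t|>n}|R|^2\\
&\le\frac Cn\sum_{k\ge0}2^{-2qk}(2^kT)^{2\alpha+1}+\frac Cn\le\frac{CT^{2\alpha+1}}n.
\end{align*}
The result follows from \eqref{dR} and \eqref{reduce}.

\smallskip\noindent{\bf 2)} Take $T=(\ln n/(4\beta))^{1/\rho}$. Then $|\phi_\varepsilon|^2\ge\kappa^2n^{-1/2}$ on $[-T,T]$. By \eqref{phiR}, the term $T^{-s}$ dominates in \eqref{dR}.

\smallskip\noindent{\bf 3)} On $U=[-M^{-1/2},M^{-1/2}]$ we have $|\phi_\varepsilon|\ge1/2$, so $\|R\|_{2,U}\le Cn^{-1/2}\ln n$. Since $|R(z)|\le Ce^{(2M+1)|z|}$, the Taylor coefficient of $R$ of order $k\ge1$ is at most $(C/k)^k$. The Taylor polynomial of degree $N$ is therefore within $(C/N)^N$ of $R$ on $U$. It is within $(CT/N)^N$ of $R$ on $[-T,T]$, if $1\le T\le cN$.

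By expansion in Legendre polynomials, any polynomial $p$ of degree at most $N$ satisfies $\sup_{[-T,T]}|p|\le(CT)^N\|p\|_{2,U}$. Hence
\[
\sup_{[-T,T]}|R|\le(CT)^Nn^{-1/2}\ln n+(CT/N)^N.
\]
Take $N=\lfloor\ln n/(4\ln\ln n)\rfloor$ and $T=cN$ with $c$ small. The right side is at most $n^{-1/4}\ln n+e^{-N}$, and $T^{-s}$ again dominates in \eqref{dR}.\hfill$\Box$

\subsection{Proof of Theorem \ref{lower}}
Let $g=\1_{[0,1]}$. Let $\xi$ have the logistic density $\varphi$, which satisfies $|\varphi^{(k)}|\le C_k\varphi$ and $\varphi(y-x)\asymp\varphi(y)$ for bounded $x$. Let $\varepsilon+\alpha$ have the gamma density $K$ with $K^*(t)=(1-it)^{-\alpha}$. We use $Z+\alpha$ as the observation.

The perturbations must be hard to detect through every function of $Y$, and not only through its mean. We achieve this with Prouhet's signs $\epsilon_l=\pm1$, defined for an integer $q\ge\alpha$ by
\[
\sum_{0\le l<2^q}\epsilon_lz^l=\prod_{0\le p<q}(1-z^{2^p}).
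\]
Let $\psi\ne0$ be smooth with support in $(0,1)$, and $\Psi=\sum_l\epsilon_l\psi(\cdot-l)$. Let $f_0$ be smooth, zero on $[0,3/4]$, with $f_0(1)=1$. Put $h=n^{-1/(2s+2\alpha+1)}$, $N=\lfloor2^{-q-1}/h\rfloor$, $x_k=1/4+k2^qh$, and
\[
f_\varsigma=f_0+h^s\sum_{0\le k<N}\varsigma_k\Psi\big((\cdot-x_k)/h\big),\qquad\varsigma\in\{-1,1\}^N.
\]
The perturbation is supported in $A$, and its $H^p$ norm is $O(h^{s-p})$ for each integer $p\ge0$. By interpolation, these models belong to $\mathcal P_{s,r}(\alpha)$ when $M$ is large.

Changing the sign $\varsigma_k$ changes $\varphi(y-f_\varsigma(x))$ by
\[
\Delta_y(x)=\pm\sum_l\epsilon_l\,\omega_y\big((x-x_k)/h-l\big),\qquad\omega_y=\varphi(y-h^s\psi)-\varphi(y+h^s\psi).
\]
Here $|\omega_y|\le Ch^s\varphi(y)\1_{[0,1]}$. The density of the observation changes by $\Delta_y*K(z)$, which vanishes for $z<1/4$. For $z\ge1/4$, this density is at least $c\varphi(y)e^{-3z/2}$.

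Let $\zeta=t-3i/4$. The product formula gives $|\Delta_y^*(\zeta)|\le Ch\min(1,|h\zeta|)^q|\omega_y^*(h\zeta)|$. Also $|K^*(\zeta)|\le C|\zeta|^{-\alpha}$. By Plancherel's formula,
\[
\int e^{3z/2}(\Delta_y*K)^2(z)dz\le Ch^{2+2\alpha}\int|\omega_y^*(h\zeta)|^2dt\le Ch^{2s+2\alpha+1}\varphi^2(y).
\]
So the $\chi^2$ divergence between neighboring models is at most $C/n$ for one observation, and is bounded for $n$ observations. Assouad's lemma (Tsybakov (2009), Theorem 2.12) bounds the risk from below by $cNh^{2s+1}\ge ch^{2s}$.\hfill$\Box$

\subsection{Proof of Theorem \ref{sharp}, parts 1 and 2}
The idea is to reverse the sign of an oscillation of $f$, and to undo this change through the phase of $\phi_\varepsilon$. This works if $g^*$ is negligible near the odd multiples of the frequency of the oscillation.

Fix $\rho\in(0,1)$ and $p>1/\rho$, and put
\[
L=(2\ln n)^{1/\rho},\quad J=\lceil2\ln n\rceil,\quad\omega=(\ln n)^p,\quad\eta=\omega^{-s}.
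\]
For large $n$ we have $\omega\ge6L$ and $\eta^J\le n^{-2}$. Let $\mathcal J$ be the set of odd integers $j$ with $|j|\le J$, and let $B_k=\bigcup_{j\in\mathcal J}[j\omega-kL,j\omega+kL]$. Suppose for the moment that $g$ is a density supported in $[0,1]$, bounded by $C$, constant on $A$, and such that
\begin{equation}\label{gap}
\|g^*\|_{2,B_4}\le Cn^{-2}.
\end{equation}

\smallskip\noindent\emph{Step 1: the regression functions.}
There exist even probability densities with arbitrarily small support whose Fourier transform is $O(e^{-|t|^{\rho'}})$ for every $\rho'<1$ (Ingham (1934)). By convolution with one of them, choose compactly supported $f_0$ and $\psi$ with this decay, such that $f_0(x)=x$ on $[0,1]$, $0\le\psi\le1$, and $\psi\ne0$ is supported in $A$. Set
\[
f_\pm(x)=f_0(x)\pm\eta\,\psi(x)\cos(\omega x).
\]
These functions are bounded in $H^s$ and satisfy $(\mathbf A_4)$. Moreover $\|f_+-f_-\|_{2,A}\ge c\eta$.

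\smallskip\noindent\emph{Step 2: the errors.}
Let $\xi$ be standard normal. Define a centered density $K_+$ with finite variance by
\[
K_+^*(t)=\tfrac12(1+t^2)^{-\alpha/2}+\tfrac12(1+|t|)e^{-|t|}.
\]
The second term shows that $K_+(x)\ge\pi^{-1}(1+x^2)^{-2}$. Let $\chi$ be real, smooth and even, equal to $1$ on $[-2,2]$ and to $0$ outside $[-3,3]$. Put
\[
Q(t)=\exp\Big\{i\pi\sum_{j\in\mathcal J}\mathrm{sign}(j)\,\chi\Big(\frac{t-j\omega}L\Big)\Big\},\qquad K_-^*=QK_+^*.
\]
Then $Q(-t)=\overline{Q(t)}$, $Q=-1$ on $B_2$ and $Q=1$ outside $B_3$. So $K_--K_+$ is a real Schwartz function, all of whose moments vanish. Bounding its Fourier transform and the fourth derivative of that transform in $\LL_1$, we get
\[
(1+x^4)\,|K_-(x)-K_+(x)|\le CL\sum_{j=1}^J(j\omega)^{-\alpha}.
\]
The right side tends to zero if $p$ is large enough, and for every $p>1/\rho$ if $\alpha>1$. Then $K_-$ is a probability density. As $|K_-^*|=K_+^*$, both laws satisfy $(\mathbf A_1)$ and $(\mathbf A_5)$.

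\smallskip\noindent\emph{Step 3: the two models cannot be distinguished.}
Let $\mathcal A$ be the set of functions $h(x)=\int e^{itx}\nu(dt)$ with $\|h\|_{\mathcal A}=\int e^{|t|^\rho}|\nu|(dt)<\infty$. It is a Banach algebra, because $|t|^\rho$ is subadditive, and it contains $1$, $f_0$ and $\psi$. In particular $\|e^{iyf_0}\|_{\mathcal A}\le e^{C|y|}$. Let $w\in\LL_2$, and let $B^L$ be the $L$-neighborhood of a set $B$. Splitting $\nu$ at $|t|=L$ and using $e^{-L^\rho}=n^{-2}$, we obtain
\begin{equation}\label{leak}
\|(hw)^*\|_{2,B}\le\|h\|_{\mathcal A}\big(\|w^*\|_{2,B^L}+n^{-2}\|w^*\|_2\big).
\end{equation}

In the model with regression function $f_\pm$ and error density $K_\pm$, the characteristic function of $(Y,Z)$ is
\[
\Phi_\pm(y,t)=e^{-y^2/2}K_\pm^*(t)\sum_{k\ge0}(\pm1)^kh_{k,y}^*(t),\qquad h_{k,y}=g\,e^{iyf_0}\,\frac{(iy\eta\psi\cos(\omega\,\cdot))^k}{k!}.
\]
Therefore $\|\Phi_+(y,\cdot)-\Phi_-(y,\cdot)\|_2\le e^{-y^2/2}\sum_kN_k$, where $N_k=\|(1-(-1)^kQ)h_{k,y}^*\|_2$. There are three cases.
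\begin{itemize}
\item For $k=0$, the factor $1-Q$ is supported in $B_3$. By \eqref{leak} and \eqref{gap}, $N_0\le Ce^{C|y|}n^{-2}$.
\item For $1\le k\le J$, the function $\cos^k(\omega x)$ is a convex combination of the $e^{-ij\omega x}$ with $|j|\le k$ and $j\equiv k$ modulo $2$. The factor $1-(-1)^kQ$ vanishes within distance $2L$ of each such $j\omega$. Recall that $g$ is constant on the support of $\psi$. Apply \eqref{leak} with $h=e^{iyf_0}\psi^{k-1}$, $w=\psi$ and $B=\{|t|\ge2L\}$. This gives $N_k\le Ce^{C|y|}(C|y|)^kn^{-2}/k!$.
\item For $k>J$, Plancherel's formula gives $N_k\le C\eta^J|y|^k/k!\le Cn^{-2}|y|^k/k!$.
\end{itemize}
Sum over $k$ and integrate in $y$. The densities $p_\pm$ of $(Y,Z)$ then satisfy $\|p_+-p_-\|_2\le Cn^{-2}$. Use the Cauchy--Schwarz inequality on the disc of radius $n^{2/3}$ and Chebyshev's inequality outside it. We get $\int|p_+-p_-|\le Cn^{-4/3}$.

The total variation distance between the laws of the two samples thus tends to zero. Le Cam's two-point bound shows that the risk is at least $c\eta^2=c(\ln n)^{-2sp}$.

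\smallskip\noindent\emph{Step 4: the design for part 2.}
Take a fixed density $g$, supported in $[0,1]$, constant and positive on $A$, with the Fourier decay of Step 1. Since $B_4\subset\{|t|\ge2L\}$, condition \eqref{gap} holds. If $\alpha>1$, we may take $\rho$ and $p$ arbitrarily close to $1$. This proves part 2.

\smallskip\noindent\emph{Step 5: the design for part 1.}
We add small boundary layers to the uniform density, which cancel the contribution of its jumps on $B_4$. Let $\Lambda=16L$, $V=J^2\Lambda$ and
\[
\Pi(z)=\prod_{j\in\mathcal J}\Big(\frac{z-j\omega}{z-j\omega+i\Lambda}\Big)^J.
\]
On $\R$, every factor has modulus at most $1$, and $\Pi(-t)=\overline{\Pi(t)}$. On $B_4$ we have $|\Pi|\le4^{-J}\le n^{-2}$. Moreover,
\[
|\Pi(t)-1|\le\sum_{j\in\mathcal J}\frac{J\Lambda}{|t-j\omega+i\Lambda|},\qquad|\Pi'(t)|\le\sum_{j\in\mathcal J}\frac{J\Lambda}{|t-j\omega+i\Lambda|^2}.
\]
Hence $\|\Pi-1\|_2\le CV$, $|\Pi(0)-1|\le CV/\omega$, and $|\Pi'|\le CV/\omega^2$ on $[-\omega/2,\omega/2]$.

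Define $w$ by $w^*(z)=i(\Pi(z)-\Pi(0))/z$. This rational function vanishes at infinity, and its poles lie on the line $\mathrm{Im}\,z=-\Lambda$. So $w$ vanishes on $(-\infty,0)$ and is a real, decaying exponential polynomial on $[0,\infty)$. Integration by parts shows that its derivative on $(0,\infty)$ has transform $\Pi-1$. Treating $|t|\le\omega/2$ and $|t|>\omega/2$ separately, we get
\begin{equation}\label{layer}
\|w\|_2\le CV/\omega,\qquad\|\dot w\|_2\le CV.
\end{equation}
On the line $\mathrm{Im}\,z=-\Lambda/2$ we have $|\Pi|=1$, and so $|w^*(z)|\le2/|z|$. By Plancherel's formula, $\int e^{\Lambda x}w^2(x)dx\le C$. Hence
\begin{equation}\label{decay}
\|w\|_{2,[1/8,\infty)}\le Ce^{-L}\le Cn^{-2}.
\end{equation}

The function $g_1(x)=\Pi(0)\1_{[0,1]}(x)+w(x)+w(1-x)$ has transform
\[
g_1^*(t)=\frac it\big(\Pi(t)-e^{it}\Pi(-t)\big),
\]
so it satisfies \eqref{gap}. Let $g_2$ be obtained by replacing $w$ with $\chi_0w$, where $\chi_0$ is a fixed smooth function equal to $1$ on $[0,1/8]$ and to $0$ on $[1/4,\infty)$. Then $g_2$ is supported in $[0,1]$ and constant on $A$. By \eqref{decay}, it still satisfies \eqref{gap}. By \eqref{layer} and interpolation,
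\[
\sup_{[0,1]}|g_2-1|\le CV\omega^{-1/2},\qquad\|g_2-1\|_{H^r([0,1])}\le CV\omega^{r-1}.
\]
Now $V$ is at most a fixed power of $\ln n$, and $r<1$. So both bounds tend to zero when $p$ is large. The density $g=g_2/\int g_2$ satisfies $(\mathbf A_2)$, $(\mathbf A_3)$ and \eqref{gap}. This proves part 1.\hfill$\Box$

\subsection{Proof of Theorem \ref{sharp}, part 3}
Let $g_0(x)=e^x\1_{[0,1]}(x)/(e-1)$, so that $|g_0^*(t)|\ge(1+|t|)^{-1}$. Let $\psi$ and $f_0$ be smooth functions with maximum $1$, supported in $(1/4,1/2)$ and $(1/2,3/4)$ respectively. Fix an integer $N\ge\max(s,r,2)$, and put
\begin{gather*}
\omega=n^{\delta/(4N)},\qquad\eta=n^{-1/4},\qquad w=\omega^{-N-2}\big(\psi\cos(\omega\,\cdot)\big)'',\\
g_\pm=g_0\pm w,\qquad f_\pm=f_0+\eta\psi/g_\pm.
\end{gather*}
The derivatives of $w$ up to order $N$ are bounded, and $w$ and $w'$ tend uniformly to zero. For large $n$, the $g_\pm$ are therefore densities with the same mean $x_0$, and $|g_\pm^*(t)|\ge\frac12(1+|t|)^{-1}$.

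In the model indexed by $\pm$, the regression function is $f_\pm$, $X$ has density $g_\pm$, $\varepsilon+x_0$ has density $g_\mp$, and $\xi$ has the logistic density $\varphi$. Both models lie in $\mathcal P''$, and $\|f_+-f_-\|_{2,A}\ge c\eta\omega^{-N}$.

The density of $(Y,Z+x_0)$ is $p_\pm(y,\cdot)=[\varphi(y-f_\pm)g_\pm]*g_\mp$. By Taylor's formula,
\[
\varphi(y-f_\pm)g_\pm=\varphi(y)g_\pm+h_y+O(\eta^2\varphi(y))\1_A,
\]
where $h_y=(\varphi(y-f_0)-\varphi(y))g_0-\eta\varphi'(y)\psi$. The first term gives the same contribution to $p_+$ and $p_-$. The function $h_y$ is smooth and supported in $A$, and each of its derivatives is $O(\varphi(y))$. Repeated integration by parts gives $|h_y*w|\le C_k\omega^{-k}\varphi(y)$ for every $k$. Taking $k$ large, we get
\[
|p_+-p_-|(y,z)\le Cn^{-1/2}\varphi(y)\1_{[1/4,7/4]}(z).
\]
For $z\in[1/4,7/4]$ we have $p_-(y,z)\ge c\varphi(y)$. So the $\chi^2$ divergence is at most $C/n$ for one observation. By the two-point bound, the risk is at least $c\eta^2\omega^{-2N}=cn^{-1/2-\delta/2}$.\hfill$\Box$

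\subsection{Proof of Theorem \ref{binary}}
Identity \eqref{mean} still holds. Since $\ell(0)\wedge\ell(b)=G(0)G(b)(F(b)-F(0))$, the bounds \eqref{basic} and Lemma \ref{kernel} also hold, in $\C^2$. For $\theta\in\mathcal K$, that lemma gives $k=0$ directly. Hence Lemma \ref{ident} holds for $\theta\in\mathcal K$, and its part (ii) needs no condition on $\nabla^2$.

The proof of Proposition \ref{stab} then applies whenever one of the two parameters lies in $\mathcal K$. Indeed, the common limit in Step 1 belongs to $\mathcal K$, and the second paragraph of Step 4 is not needed.

In the proof of Theorem \ref{upper}, the bounds on $\E\Xi_T^2$, $B$ and $V$ remain valid because $|Y|\le1$. Finally, $F$ is the ratio of the two coordinates of $u_\theta$ and $G\ge1/M$, so \eqref{reduce} holds with $e_0=0$. The rest of the proof is unchanged.\hfill$\Box$

\end{document}
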